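# ALMOST REDUCIBILITY OF SUBCRITICAL COCYCLES AND LIOUVILLE TRANSLATIONS OF TORI

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Put $\Omega_h=\{z\in\mathbb C^d:|\mathrm{Im}\,z|<h\}$, and write $\|f\|_h$ for the supremum of $\|f\|$ on $\Omega_h$. The word "periodic" will mean $\mathbb Z^d$-periodic. Fix $\alpha\in\mathbb R^d$. A *cocycle* over $\alpha$ is a periodic holomorphic map $A:\Omega_h\to GL_n(\mathbb C)$. Its iterates $A_t$, $t\in\mathbb Z$, are given by $A_0=I$ and $A_{t+1}(z)=A(z+t\alpha)A_t(z)$. A holomorphic change of frame $B$ replaces $A$ by
$$A^B(z)=B(z+\alpha)\,A(z)\,B(z)^{-1}.\tag{1.1}$$
The cocycle is *almost reducible* if there are periodic $B_j$, defined on one tube $\Omega_{h'}$, such that $A^{B_j}$ converges uniformly there to a constant. It is *subcritical on* $\Omega_h$ if all its Lyapunov exponents vanish there:
$$\lim_{t\to\pm\infty}\frac1{|t|}\int_{\mathbb T^d}\log\|A_t(x+iy)\|\,dx=0\qquad(|y|<h).$$
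A cocycle whose conjugates converge to a unitary constant is clearly subcritical on some tube. Avila's Almost Reducibility Conjecture, formulated for $d=1$, asserts that subcritical cocycles are almost reducible. We study this assertion for several frequencies, when $\alpha$ may have arbitrarily bad small divisors.

Write $\langle s\rangle$ for the distance from $s$ to $\mathbb Z$, and $\mathbf e(s)=e^{2\pi is}$. A vector $\alpha$ is *minimal* if $\langle k\cdot\alpha\rangle>0$ for all integer vectors $k\ne0$. It is *Diophantine* if $\langle k\cdot\alpha\rangle\ge c|k|^{-\mu}$ for some $c,\mu>0$. The theorem below concerns an explicit class of minimal vectors, called *admissible* and defined in (1.4).

**Theorem 1.2.** *Let $\alpha$ be admissible, let $A$ be subcritical on $\Omega_h$, and let $h'<h$. Then there are periodic holomorphic maps $B_j:\Omega_{h'}\to GL_n(\mathbb C)$ such that $A^{B_j}$ converges uniformly on $\Omega_{h'}$ to a constant unitary matrix. If $A(\mathbb R^d)\subset SL_2(\mathbb R)$, one can take $B_j(\mathbb R^d)\subset SL_2(\mathbb R)$, and the limit is a rotation. Furthermore:*

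*(i) A minimal vector is admissible if some $d-1$ of its coordinates form a Diophantine vector. The remaining coordinate is arbitrary.*

*(ii) For $d=2$, a minimal vector is admissible if $\max_i\langle q\alpha_i\rangle\ge cq^{-\mu}$ for some $c,\mu>0$ and all integers $q\ge1$.*

*(iii) The admissible vectors contain a dense $G_\delta$ subset of $\mathbb R^d$.*

*(iv) For $d\ge2$, the minimal vectors that are not admissible form a set of Hausdorff dimension at most $d-2$.*

For one frequency and $SL_2(\mathbb R)$, the conjecture is part of the global theory of Schrödinger operators [A1]. Avila proved it for exponentially Liouville $\alpha$ in [A2], and for the remaining $\alpha$, by a different method, in [A3]. See also [G], and [HY] for the local problem. One-frequency cocycles of higher rank are treated in [IM] by means of almost invariant Hermitian metrics.

For $d\ge2$, the published almost reducibility theorems known to us are perturbative, and they impose an arithmetic condition on the whole of $\alpha$, see [E1], [E2], [C]. Frequency vectors with one Liouville direction appear in perturbative KAM theory in [XYZ]. Theorem 1.2 needs neither closeness to a constant nor a lower bound for $\langle k\cdot\alpha\rangle$ valid for all $k$. For comparison, the vectors with $\limsup|k|^{-1}\log(1/\langle k\cdot\alpha\rangle)=\infty$ form a residual set, and the minimal ones among them have dimension at least $d-1$. So none of (i)–(iv) is accessible to a theorem that excludes exponentially small divisors.

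We do not settle the problem for non-admissible vectors. Roughly speaking, admissibility allows only one resonant direction at a time. The following example shows that two resonant directions bring a new obstruction.

**Proposition 1.3.** *For $d=2$ and $\alpha=0$ there is an entire $SL_2(\mathbb C)$-cocycle that is subcritical on every tube and is not almost reducible.*

**Proof.** Put $v(z)=(\mathbf e(z_1)-1,\ \mathbf e(z_2)-1)$ and $A\xi=\xi+\det(v,\xi)\,v$. The iterates grow linearly. Suppose that $B_jAB_j^{-1}$ converges to a constant on some tube. The constant is $I$, since $A(0)=I$. Dividing by a square root of the determinant, we may assume $\det B_j=1$. Then $\|B_jAB_j^{-1}-I\|=|B_jv|^2$, so $B_jv\to0$ uniformly. But the Jacobian determinant of $B_jv$ at $0$ is $-4\pi^2$ for every $j$. This contradicts Cauchy's estimates. $\square$

Set $\zeta(R)=\min_{0<|k|\le R}\langle k\cdot\alpha\rangle$. We call $\alpha$ **admissible** if there are positive integers $\tau,\kappa$ such that, for infinitely many integers $R$,
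$$\zeta(R)\ge R^{-\tau},\quad\text{and}\quad\{k\in\mathbb Z^d:\ |k|\le R^{\tau+d+2},\ \langle k\cdot\alpha\rangle\le R^{-\kappa}\}\ \text{ lies on a line}.\tag{1.4}$$

Subcriticality gives no rate in the estimate $\log\|A_t\|=o(t)$. The first step of the proof supplies one, for every minimal vector.

**Theorem 1.5.** *Let $\alpha$ be minimal and let $A:\Omega_h\to SL_n(\mathbb C)$ be subcritical. For any $h'<h$ and $b>0$ there is $C$ such that, for all $R\ge C$ and $t\in\mathbb Z$,*
$$\log\|A_t\|_{h'}\le C\,\frac{R^{d+1}}{\zeta(R)}+R^{-b}|t|.$$

This is proved in §2. In §3 we use it to show that, up to exponentially small errors, the cocycle comes from the one-dimensional quotient of the torus determined by the line in (1.4). On that quotient no small divisor estimate is available. In §4 we use the Dirichlet problem for flat Hermitian metrics instead.

## 2. From Lyapunov exponents to growth estimates.

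In this section $\alpha$ is minimal and $\det A=1$. Until the proof of theorem 1.5, constants $C$ depend only on $n$, $d$ and the widths of the tubes involved.

The idea of comparing finite-scale exponents across all scales, using subharmonicity and almost invariance, is due to [GS], [BJ] and, for arbitrary frequency vectors, [Bo]. It is applied to subcritical cocycles in [A3]. Those papers rely on the avalanche principle. We use the following substitute, which needs no gap between singular values.

**Lemma 2.1.** *Let $P_0\ge\dots\ge P_{n+1}$ and $Q_0\le\dots\le Q_{n+1}$ be positive definite Hermitian $n\times n$ matrices, and put $f(i,j)=\log\det(P_i+Q_j)$. Then, for some $1\le i\le n+1$,*
$$|f(i-1,i-1)+f(i,i)-f(i-1,i)-f(i,i-1)|\le C.$$

**Proof.** The matrices $Q_i^{-1}P_i$ have $n(n+2)$ eigenvalues in all. So for some $\lambda=16^j$, $0\le j\le n(n+2)$, none of them lies in $(\lambda/4,4\lambda)$. Multiplying all $Q_i$ by $\lambda$ changes $f$ by at most $C$, so we may assume $\lambda=1$.

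The number of positive eigenvalues of $P_i-Q_i$ is non-increasing in $i$. It therefore takes the same value $p$ at two consecutive indices $i-1,i$. We obtain a $p$-dimensional subspace $U_+$ on which $P_i\ge4Q_i$, and an $(n-p)$-dimensional subspace $U_-$ on which $Q_{i-1}\ge4P_{i-1}$.

Let $P\in\{P_{i-1},P_i\}$, $Q\in\{Q_{i-1},Q_i\}$ and $H=P+Q$. By monotonicity, $Q\le H/5$ on $U_+$ and $P\le H/5$ on $U_-$. Hence $\mathbb C^n=U_+\oplus U_-$, and for $\xi_\pm\in U_\pm$
$$|H(\xi_+,\xi_-)|\le|\xi_+|_P|\xi_-|_P+|\xi_+|_Q|\xi_-|_Q\le\tfrac2{\sqrt5}\,|\xi_+|_H|\xi_-|_H .$$
Thus $H$ is comparable to $P|_{U_+}\oplus Q|_{U_-}$, with absolute constants. In a basis adapted to the decomposition,
$$\log\det H=\log\det P|_{U_+}+\log\det Q|_{U_-}+O(1).$$
The main terms cancel in the alternating sum, and so does the effect of the change of basis. $\square$

**Lemma 2.2.** *For $\rho\ge2$, the numbers $-\log\langle k\cdot\alpha\rangle$, $0<|k|\le\rho$, can be covered by $d+1$ intervals of length $C\log\rho$.*

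**Proof.** Assume $\alpha\in[0,1)^d$. Attach to $k$ a vector $(k,l)\in\mathbb Z^{d+1}$ with $|k\cdot\alpha-l|=\langle k\cdot\alpha\rangle$. By Cramer's rule, any $d+2$ such vectors satisfy a non-trivial integer relation with coefficients at most $C\rho^{d+1}$. Among the vectors that occur in the relation, the largest value of $\langle k\cdot\alpha\rangle$ is then at most $C\rho^{d+1}$ times the next one. So among any $d+2$ of our numbers, two are within $C\log\rho$ of each other. The lemma follows by taking a maximal separated subset. $\square$

**Proposition 2.3.** *Let $A$ be subcritical on $\Omega_h$, and let $h'<h$ and $R\ge C$. Suppose that $\log\|A_t\|_h\le a+\delta t$ for all $t\ge0$, where*
$$a\ge R,\qquad R^{d+1}/\zeta(R)\le a/\delta\le e^a .$$
*Then $\log\|A_t\|_{h'}\le Ca+C\,\frac{\log R}{R}\,\delta t$ for all $t\ge0$.*

**Proof.** Put $H_s=A_s^*A_s$ and $u_m=\log\det\sum_{0\le s<m}H_s$. The function $u_m$ is smooth, and it is plurisubharmonic by the Cauchy–Binet formula. Since $H_0=I$, we have $u_1=0$ and $0\le2\log\|A_t\|\le u_{t+1}$. Since $\det A=1$,
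$$\log\det\sum_{i\le s<j}H_s(z)=u_{j-i}(z+i\alpha).\tag{2.4}$$
Let $m_0=\lceil a/\delta\rceil$. For $m\ge m_0$, both $a$ and $\log m$ are at most $\delta m$, so that $u_m\le5n\delta m$ on $\Omega_h$.

Let $F(m,y)=\int u_m(x+iy)\,dx$ and $\sigma(m,y)=F(m+1,y)-F(m,y)\ge0$. For a fixed matrix $X\ge0$, the quantity $\log\det(Z+X)-\log\det Z$ decreases as $Z>0$ increases. By (2.4) this gives
$$u_{m+1}(z)+u_{m-1}(z+\alpha)\le u_m(z)+u_m(z+\alpha).$$
So $\sigma(m,y)$ is non-increasing in $m$. In particular $\sigma(m,y)\le F(m+1,y)/m\le C\delta$ for $m\ge m_0$. Next, for any $p\ge1$,
$$\max_{s<m}\log\|A_s(z)\|\le p\log\|A\|_h+\sum_{0\le j<m/p}\log\|A_p(z+jp\alpha)\|.$$
Subcriticality therefore implies $F(m,y)=o(m)$, that is, $\sigma(m,y)\to0$.

Let $\mathcal X=\mathbb T^d\times\{|y|<(h+h')/2\}$. Write $F(m)=\int_{\mathcal X}u_m$ and $\sigma(m)=F(m+1)-F(m)$. Then $\sigma(m)$ decreases to $0$. We bound $\sigma$ by adding up its decrements.

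Let $\ell=n+3$ and let $t\ge m_0$ be even. Apply lemma 2.1 to
$$P_i=\sum_{it\le s<(n+2)t}H_s(z),\qquad Q_j=\sum_{(n+2)t\le s<(\ell+j)t}H_s(z).$$
By (2.4), the $i$-th alternating sum equals $c(z+(i-1)t\alpha)$, where
$$c(z)=u_{\ell t}(z)+u_{\ell t}(z+t\alpha)-u_{(\ell+1)t}(z)-u_{(\ell-1)t}(z+t\alpha).$$
Hence $c(z)\le C+\sum_{i=1}^n|c(z+it\alpha)-c(z+(i-1)t\alpha)|$. On the other hand,
$$\int_{\mathcal X}c=\sum_{j=0}^{t-1}\big(\sigma(\ell t-1-j)-\sigma(\ell t+j)\big)\ge\frac t2\Big(\sigma\big((\ell-\tfrac12)t\big)-\sigma\big((\ell+\tfrac12)t\big)\Big).$$
It follows that
$$\sigma\big((\ell-\tfrac12)t\big)-\sigma\big((\ell+\tfrac12)t\big)\le\frac Ct+\frac Ct\max_m\|u_m(\cdot+t\alpha)-u_m\|_{L^2(\mathcal X)},\tag{2.5}$$
where $m$ ranges over $(\ell-1)t$, $\ell t$, $(\ell+1)t$.

We need two estimates for the Fourier coefficients $\hat u_m(k,y)$. A non-negative subharmonic function satisfies Caccioppoli's inequality $\int\chi^2|\nabla u|^2\le4\int u^2|\nabla\chi|^2$ for every cutoff $\chi$. This gives
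$$\sum_k|k|^2\int_{|y|<(h+h')/2}|\hat u_m(k,y)|^2\,dy\le C(\delta t)^2 .$$
Further, $u_m(z)$ and $u_m(z+\alpha)$ are both at most $u_{m+1}(z)$. Their difference thus has $L^1(dx)$-norm at most $2\sigma(m,y)\le C\delta$. So $|\hat u_m(k,y)|\le C\delta\min(t,\langle k\cdot\alpha\rangle^{-1})$, and
$$|\mathbf e(tk\cdot\alpha)-1|\,|\hat u_m(k,y)|\le C\delta t\,\varphi(t\langle k\cdot\alpha\rangle),\qquad\varphi(s)=\min(s,1/s).$$
Using the better of the two estimates on each dyadic shell, we see that the right-hand side of (2.5) is at most $C/t+C\delta\sum_{j\ge1}\eta_j(t)$, where
$$\eta_j(t)=\min\Big(2^{-j},\ 2^{jd}\max_{2^{j-1}\le|k|<2^j}\varphi(t\langle k\cdot\alpha\rangle)\Big).$$

Choose even integers $t_0=2m_0<t_1<\dots$ with $1+\frac1{2\ell}\le t_{i+1}/t_i\le1+\frac1\ell$. If $2^j\le R$, then
$$\sum_i\eta_j(t_i)\le\frac{C2^{jd}}{t_0\zeta(R)}\le C2^{jd}R^{-d-1}.$$
If $2^j>R$, take the intervals of lemma 2.2 for $\rho=2^j$. The numbers $\log t_i$ are uniformly separated, so at most $Cj$ of them lie within distance $(d+1)j$ of these intervals. Each of those contributes at most $2^{-j}$ to $\sum_i\eta_j(t_i)$. Since $\varphi(s)=e^{-|\log s|}$, the others contribute at most $C2^{jd}e^{-(d+1)j}$ in total. Thus $\sum_i\eta_j(t_i)\le Cj2^{-j}$, and altogether $\sum_{i,j}\eta_j(t_i)\le C\log R/R$.

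We have $(\ell-\frac12)t_{i+1}\le(\ell+\frac12)t_i$ and $1/t_0\le\delta/R$. Summing (2.5) over $t=t_i$ and using $\sigma(m)\to0$, we get
$$\sigma(m_1)\le C\delta\,\frac{\log R}R,\qquad m_1=(\ell-\tfrac12)t_0.$$
Also $F(m_1)\le C\delta m_1\le Ca$. Hence $F(m)\le Ca+C\delta m\log R/R$ for all $m$. The sub-mean value inequality gives $\|u_m\|_{h'}\le CF(m)$, and the proposition follows. $\square$

**Proof of theorem 1.5.** Decreasing $h$ slightly, we may assume that $A$ is bounded. Put $\delta_0=1+\log\|A\|_h$ and $a_0=\delta_0R^{d+1}/\zeta(R)$. Fix an integer $J>2b$ and widths $h=h_0>\dots>h_J=h'$. For a suitable constant $C$ and all large $R$, the pairs $(a_j,\delta_j)=(C^ja_0,R^{-j/2}\delta_0)$, $j\le J$, satisfy the numerical conditions of proposition 2.3. By induction, $\log\|A_t\|_{h_j}\le a_j+\delta_jt$ for $t\ge0$. Take $j=J$, and use $\|A_{-t}\|_{h'}\le\|A_t\|_{h'}^{n-1}$ for negative times. $\square$

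## 3. Passing to a double covering.

Let $\alpha$ be admissible, and let $A$ be subcritical with $\det A=1$. The integer $R$ tends to infinity through values satisfying (1.4), and all objects below depend on it. Constants $C,c>0$ do not. Put
$$K=R^{\tau+d+1},\qquad\rho=RK,\qquad\gamma=R^{-\kappa-1},\qquad L=\rho/\gamma,\qquad N=\rho L .$$
By theorem 1.5, after an arbitrarily small decrease of $h$,
$$\log\|A_t^{\pm1}\|_h\le CK+|t|/L\qquad(t\in\mathbb Z).\tag{3.1}$$
We may take the line in (1.4) to be rational. Let $u$ be a unit vector on it, and let $V=u^\perp\subset\mathbb R^d$. For a vector or matrix function $f$ put $(Tf)(z)=A(z)^{-1}f(z+\alpha)$.

Suppose a scale $r=r(R)\to\infty$ is given. Consider functions $f=f_R$ which, for each $h'<h$, are defined on $\Omega_{h'}$ when $R$ is large. We call $f$ *moderate* if $\|f\|_{h'}\le e^{o(r)}$ for every $h'<h$. We write $f\approx g$ if, for every $h'<h$, there is $c>0$ such that $\|f-g\|_{h'}\le e^{-cr}$ for large $R$. This relation is preserved under multiplication by moderate functions.

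**Theorem 3.2.** *There are a scale $r$ with $r/K\to\infty$, an integer $p\le nN$, and moderate $2\mathbb Z^d$-periodic holomorphic matrices $G$ and $Q$, of sizes $n\times p$ and $p\times n$, with the following properties.*

*(i) $GQ=I$.*

*(ii) Uniformly in $v\in V$,*
$$G(z+v)Q(z)G(z)\approx G(z+v),\qquad G(z+v)Q(z)(TG)(z)\approx(TG)(z+v).$$

*(iii) For each $l\in\mathbb Z^d$ there is a constant real matrix $E_l$ with $E_l^2=I$, $G(z+l)=G(z)E_l$ and $Q(z+l)=E_lQ(z)$.*

*(iv) If $A$ is real on $\mathbb R^d$, there is a constant real matrix $E$ with $E^2=I$, $\overline{G(\bar z)}=G(z)E$ and $\overline{Q(\bar z)}=EQ(z)$.*

The columns of $G$ will be approximate eigenfunctions of $T$. For $d=1$, such functions and their determinants are used in [AJ] and [A2]. For $\theta\in N^{-1}\mathbb Z/\mathbb Z$ set
$$P_\theta(z)=\frac1N\sum_{t\in\mathbb Z}e^{-t^2/L^2}\,\mathbf e(-t\theta)\,A_t(z)^{-1}.$$

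**Definition.** A *wave of phase* $\theta$ is a column of $P_\theta$ or of $TP_\theta$.

By (3.1), every wave has norm at most $e^{CK}$ on $\Omega_h$, and
$$\sum_\theta P_\theta=\sum_{j\in\mathbb Z}e^{-j^2\rho^2}A_{jN}^{-1}=I+O(e^{-\rho}).\tag{3.3}$$

**Lemma 3.4.** *Let $D$ be the determinant of $n$ waves, of phases $\theta_1,\dots,\theta_n$. If $\langle k\cdot\alpha-\sum\theta_a\rangle\ge\gamma$ and $R$ is large, then $|\hat D(k)|\le e^{-\rho^2/n}$.*

**Proof.** The $a$-th wave is $N^{-1}\sum_te^{-t^2/L^2}\mathbf e(-t\theta_a)T^{t+\epsilon_a}\xi_a$, where $\xi_a$ is a constant unit vector and $\epsilon_a\in\{0,1\}$. For $\mathbf t\in\mathbb Z^n$ put $d_{\mathbf t}=\det(T^{t_a+\epsilon_a}\xi_a)_a$, and let $\mathbf 1=(1,\dots,1)$. Since $\det A=1$, we have $d_{\mathbf t+s\mathbf 1}(z)=d_{\mathbf t}(z+s\alpha)$.

Choose in each class of $\mathbb Z^n/\mathbb Z\mathbf 1$ the representative $\mathbf t$ whose mean coordinate $\bar t$ lies in $[0,1)$. With $\beta=k\cdot\alpha-\sum\theta_a$ we obtain
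$$|\hat D(k)|\le\sum_{\mathbf t}e^{-(|\mathbf t|^2-n\bar t^2)/L^2}\,|\hat d_{\mathbf t}(k)|\cdot\Big|\sum_{s\in\mathbb Z}e^{-n(s+\bar t)^2/L^2}\mathbf e(s\beta)\Big|.$$
By Poisson summation, the inner sum is at most $CL\,e^{-\pi^2L^2\langle\beta\rangle^2/n}\le CL\,e^{-\pi^2\rho^2/n}$. By (3.1), the remaining sum over $\mathbf t$ is at most $e^{CK}$. $\square$

**Lemma 3.5.** *Let $h'<h''<h$. Let $D$ be a periodic holomorphic function with $\|D\|_h\le e^{M}$ and $|\hat D(0)|\ge e^{-M}$, where $M\ge1$. Then $\|f\|_{h'}\le e^{CM}\|Df\|_{h''}$ for every periodic holomorphic $f$ on $\Omega_{h''}$.*

**Proof.** The function $M^{-1}\log|D|-1$ is subharmonic and non-positive on $\Omega_h$, and it is at least $-2$ at some point of $[0,1]^d$. Such functions form a bounded set in $L^1_{\rm loc}$, see [H, Theorem 4.1.9]. Now apply the sub-mean value inequality, on balls of a fixed small radius, to $\log|f|\le\log\|Df\|_{h''}-\log|D|$. $\square$

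**Proof of theorem 3.2.** Expand the determinant of (3.3) by columns. We find waves $s_1,\dots,s_n$, of phases $\theta_1,\dots,\theta_n$, such that the matrix $S=(s_1,\dots,s_n)$ and $D=\det S$ satisfy $|\hat D(0)|\ge N^{-n}/2$. Lemma 3.4 forces $\langle\sum\theta_a\rangle<\gamma$. Lemma 3.5 applies to $D$ and to its real translates, with $M=CK$.

Let $g$ be a wave of phase $\theta$, and let $D_a(g)$ be the determinant of $S$ with $s_a$ replaced by $g$. These determinants are the coordinates of $\mathrm{adj}(S)g$. Their Fourier coefficients are at most $e^{CK-2\pi h|k|}$. Together with lemma 3.4 this gives, for $s\le\rho$ and $h'<h$,
$$\Big\|D_a(g)-\sum_{|k|\le s,\ \langle k\cdot\alpha-\theta+\theta_a\rangle<2\gamma}\widehat{D_a(g)}(k)\,\mathbf e(k\cdot z)\Big\|_{h'}\le e^{CK-cs}.\tag{3.6}$$

We remove the resonant monomials in (3.6), up to functions of $u\cdot z$, by multiplying each wave by a character of a double covering of the torus. This shearing is the device used to remove resonances in [E1], and to make an aligned loop constant on a finite covering in [BG, Theorem 3.1]. We must choose the characters consistently and keep them small.

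Call the phases $\pm\theta_1,\dots,\pm\theta_n$ *centres*. Let $\Gamma(s)$ be the graph whose vertices are all the phases, with an edge labelled $k\in\mathbb Z^d$ from a centre $\theta'$ to a phase $\theta$ whenever
$$|k|\le s,\qquad\langle k\cdot\alpha-\theta+\theta'\rangle<2\gamma .$$
An edge traversed backwards has label $-k$. Put $r_i=KR^{(i+1)/(2n+2)}$ for $0\le i\le2n$. The components of $\Gamma(r_i)$ partition the centres, and the partition becomes coarser as $i$ grows. There are at most $2n$ centres, so it is the same for two consecutive scales $r'=r_i$ and $r=r_{i+1}$. Note that $K=o(r')$, $r'=o(r)$ and $r=o(\rho)$.

Let $\Theta$ be the union of the components of $\Gamma(r')$ that contain centres. Then $\Theta=-\Theta$. If $g$ has phase outside $\Theta$, the sum in (3.6) is empty for $s=r'$. Since $Dg=\sum_aD_a(g)s_a$, lemma 3.5 gives $\|g\|_{h'}\le e^{CK-cr'}$. By (3.3), the matrix $J=\sum_{\theta\in\Theta}P_\theta$ therefore tends to $I$ on every $\Omega_{h'}$.

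Choose a root in each of these components. For $\theta\in\Theta$, let $m_0(\theta)$ be the sum of the labels along a simple path in $\Gamma(r')$ from the root to $\theta$. Every edge has a centre at one end, so the path has at most $4n$ edges. Hence $|m_0(\theta)|\le4nr'$.

Consider now an edge of the larger graph $\Gamma(r)$, with label $k$, from a centre $\theta'$ to some $\theta\in\Theta$. By the choice of $r'$ and $r$, the phases $\theta$ and $\theta'$ have the same root. So the vector $k'=m_0(\theta)-m_0(\theta')-k$ satisfies
$$|k'|\le(8n+1)r\le\rho,\qquad\langle k'\cdot\alpha\rangle\le2(8n+1)\gamma\le R^{-\kappa}.$$
By (1.4), $k'\in\mathbb Ru$. The same applies to the edge from $-\theta'$ to $-\theta$ with label $-k$. Thus the odd function $m(\theta)=\frac12(m_0(\theta)-m_0(-\theta))\in\frac12\mathbb Z^d$ satisfies $m(\theta)-m(\theta')-k\in\mathbb Ru$. Taking $s=r$ in (3.6), we conclude that
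$$D_a(g)(z+v)\approx\mathbf e\big((m(\theta)-m(\theta_a))\cdot v\big)\,D_a(g)(z),\tag{3.7}$$
uniformly in $v\in V$ and in the waves $g$ of phase $\theta\in\Theta$.

Define a row of blocks and a column of blocks, indexed by $\theta\in\Theta$:
$$G(z)=\big(\mathbf e(-m(\theta)\cdot z)\,P_\theta(z)\big)_\theta,\qquad Q(z)=\big(\mathbf e(m(\theta)\cdot z)\,J(z)^{-1}\big)_\theta .$$
They are moderate because $|m(\theta)|=o(r)$. Part (i) is clear, and (iii) holds with diagonal matrices of signs. If $A$ is real, then $\overline{P_\theta(\bar z)}=P_{-\theta}(z)$. Since $m$ is odd, (iv) holds with the permutation of blocks $\theta\mapsto-\theta$.

To prove (ii), put
$$\Phi_v(z)=S(z+v)\cdot\mathrm{diag}\big(\mathbf e(-m(\theta_a)\cdot v)\big)_a\cdot\mathrm{adj}\,S(z).$$
By (3.7), every wave $g$ of phase $\theta\in\Theta$ satisfies
$$\Phi_v(z)g(z)\approx D(z+v)\,\mathbf e(-m(\theta)\cdot v)\,g(z+v).\tag{3.8}$$
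Apply this to the columns of $P_\theta$, sum over $\Theta$, and multiply on the right by $J(z)^{-1}$. The result is $\Phi_v(z)\approx D(z+v)G(z+v)Q(z)$. Substitute it into (3.8) and divide by $D(z+v)$, using lemma 3.5. We get
$$G(z+v)Q(z)g(z)\approx\mathbf e(-m(\theta)\cdot v)\,g(z+v).$$
So the function $\tilde g=\mathbf e(-m(\theta)\cdot z)g$ satisfies $G(z+v)Q(z)\tilde g(z)\approx\tilde g(z+v)$. Up to a constant of modulus one, every column of $G$ and of $TG$ is such a function. $\square$

## 4. Flat metrics and almost reducibility.

We use the solution of the Dirichlet problem for flat Hermitian metrics on a Riemann surface with boundary [D, Theorem 1], see also [CS], [W]. For an annulus it takes the following form.

**Theorem 4.1.** *Let $\mathcal F$ be a holomorphic vector bundle of rank $n$ on a neighbourhood of the annulus $\{|\mathrm{Im}\,w|\le h_1\}/\varpi\mathbb Z$, $\varpi>0$, with a smooth Hermitian metric over the two boundary circles. Then there is a frame $X(w):\mathbb C^n\to\mathcal F_w$, continuous on the closed strip, holomorphic inside and orthonormal on the boundary, such that $X(w+\varpi)=X(w)U$ with $U$ constant and unitary.*

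The frame is unique up to a constant unitary factor on the right. Indeed, for two such frames, the maximum principle on the annulus shows that $X_1^{-1}X_2$ and its inverse have norm at most $1$. A holomorphic function with unitary values is constant.

The boundary data will be an almost invariant metric of the standard kind, cf. [BN]. For the relation between such metrics and analytic almost reducibility when $d=1$, see [IM].

**Proposition 4.2.** *Let $\alpha$ and $A$ be as in §3, and let $h_1<h$. There are holomorphic maps $B_j:\Omega_{h_1}\to GL_n(\mathbb C)$ such that $B_j^*B_j$ is periodic and $\limsup\|(A^{B_j})^{-1}\|_{h_1}\le1$. One can take $B_j(0)$ positive definite, and $B_j$ real on $\mathbb R^d$ if $A$ is.*

**Proof.** Take $G$ and $Q$ from theorem 3.2. Let $\mathbb Ef(z)$ denote the average of $f(z+v)$ over the torus $V/(V\cap2\mathbb Z^d)$. If $f$ is holomorphic and $2\mathbb Z^d$-periodic on $\Omega_{h'}$, then $\mathbb Ef$ is a holomorphic function of $w=u\cdot z$, $|\mathrm{Im}\,w|<h'$. It has period $\varpi$, where $u\cdot2\mathbb Z^d=\varpi\mathbb Z$. Put
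$$\Pi=\mathbb E(QG),\qquad\Xi=\mathbb E(Q\cdot TG),\qquad\omega=u\cdot\alpha .$$
Replace $(z,v)$ by $(z+v,-v)$ in theorem 3.2(ii), and average over $v$. This gives $G\Pi\approx G$ and $G\Xi\approx TG$. In particular $\Pi^2=\mathbb E(QG\Pi)\approx\Pi$. Therefore
$$\Pi_0=\tfrac12I+(\Pi-\tfrac12I)\big(I+4(\Pi^2-\Pi)\big)^{-1/2}$$
is an exact idempotent, holomorphic in $w$, and $\Pi_0\approx\Pi$. Since $\mathrm{tr}\,\Pi=\mathbb E\,\mathrm{tr}(GQ)=n$, the image $\mathcal F$ of $\Pi_0$ is a holomorphic bundle of rank $n$ on an annulus.

We have $G\Pi_0Q\approx I$. So $G(z):\mathcal F_w\to\mathbb C^n$ is an isomorphism, with moderate inverse $\Psi=\Pi_0Q(G\Pi_0Q)^{-1}$. Moreover,
$$G(z)\,\Pi_0(w)\Xi(w)\approx A(z)^{-1}G(z+\alpha).\tag{4.3}$$

Next, set $H=\sum_{t\in\mathbb Z}e^{-4|t|/L}A_t^*A_t$. By (3.1), $H$ is real analytic and $I\le H\le e^{CK}I$. A shift of the summation index gives
$$|A(z)^{-1}\xi|_{H(z)}\le e^{2/L}|\xi|_{H(z+\alpha)} .$$
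For $\mathrm{Im}\,w=\pm h_1$ and $f\in\mathcal F_w$, let $|f|_w^2$ be the average of $|G(z)f|^2_{H(z)}$ over $z=wu+v$, where $v\in V/(V\cap2\mathbb Z^d)$. This is a smooth metric on $\mathcal F$ over the boundary circles. It differs from the Euclidean one by a factor $e^{o(r)}$, because $G$ and $\Psi$ are moderate. Hence (4.3) implies
$$|\Pi_0(w)\Xi(w)f|_w\le(1+o(1))\,|f|_{w+\omega}\qquad(f\in\mathcal F_{w+\omega}).$$

Let $X$ be the frame given by theorem 4.1 for this metric. Put
$$Y=X^{-1}\Pi_0,\qquad M(w)=Y(w)\,\Xi(w)\,X(w+\omega).$$
The norms of $X$, $Y$ and $M$ are subharmonic functions on the annulus. On the boundary, $\|X\|,\|Y\|\le e^{o(r)}$ and $\|M\|\le1+o(1)$. By the maximum principle these bounds hold throughout. No property of the real number $\omega$ has been used.

Define $W(z)=G(z)X(u\cdot z)$ on $\Omega_{h_1}$, and $B=W^{-1}=Y\Psi$. Then $\|B\|_{h_1}\le e^{o(r)}$, and (4.3) yields
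$$(A^B)^{-1}(z)=B(z)A(z)^{-1}G(z+\alpha)X(w+\omega)=M(w)+O(e^{-cr}).$$
This is the required estimate, as $R\to\infty$.

It remains to check the symmetries. By theorem 3.2(iii), $E_l$ maps $\mathcal F_{w+u\cdot l}$ to $\mathcal F_w$ and preserves the boundary metric. By uniqueness, $E_lX(w+u\cdot l)=X(w)U_l$ with $U_l$ constant and unitary. So $W(z+l)=W(z)U_l$, and $B^*B$ is periodic. If $A$ is real, the same argument applied to $E\,\overline{X(\bar w)}$ shows that $\overline{B(\bar z)}B(z)^{-1}$ is a constant unitary matrix.

Finally, multiply $B$ on the left by a unitary constant so that $B(0)$ is positive definite. This preserves all the properties above. In the real case, uniqueness of the polar decomposition at $z=0$ now gives $\overline{B(\bar z)}=B(z)$. $\square$

**Lemma 4.4.** *Let $\det A=1$, and let $B_j$ be as in proposition 4.2. Then there are periodic holomorphic $B_j'$ such that a subsequence of $A^{B'_j}$ converges to a unitary constant, uniformly on every $\Omega_{h'}$ with $h'<h_1$. If $A(\mathbb R^d)\subset SL_2(\mathbb R)$, one can take $B_j'(\mathbb R^d)\subset SL_2(\mathbb R)$.*

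**Proof.** By Montel's theorem we may assume that $Z_j=(A^{B_j})^{-1}$ converges locally uniformly to some $Z$ with $\|Z\|\le1$. Since $|\det B_j|$ is periodic, $\log|\det Z_j|$ has mean zero on $\mathbb T^d$. So it vanishes somewhere on $[0,1]^d$. Thus $|\det Z(x_*)|=1$ at some real point $x_*$, and $Z(x_*)$ is unitary. For a unit vector $\xi$, the holomorphic function $(Z(z)\xi,Z(x_*)\xi)$ has modulus at most $1$ and equals $1$ at $x_*$. It is therefore identically $1$, and $Z$ is constant.

Let $l_1,\dots,l_d$ be the standard basis of $\mathbb Z^d$. We have $B_j(z+l_i)=U_{ij}B_j(z)$, where $U_{1j},\dots,U_{dj}$ are commuting unitary constants. Assume that $U_{ij}\to U_i$. The identity $Z_j(z+l_i)=U_{ij}Z_j(z)U_{ij}^{-1}$ shows that $U_i$ commutes with $Z$.

Choose a branch of the logarithm that is continuous near the spectra of all the $U_i$. Put $\Lambda_{ij}=\log U_{ij}$. Then $\Lambda_{ij}\to\Lambda_i=\log U_i$, and $\Lambda_i$ commutes with $Z$. The maps
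$$B_j'(z)=\exp\Big(-\sum_iz_i\Lambda_{ij}\Big)B_j(z)$$
are periodic, and $A^{B_j'}$ converges locally uniformly to the unitary constant $\exp(-\sum\alpha_i\Lambda_i)Z^{-1}$. By periodicity the convergence is uniform on $\Omega_{h'}$.

In the case of $SL_2(\mathbb R)$, we have $\det B_j>0$ on $\mathbb R^d$. So $U_{ij}$ and $Z$ lie in $SO(2)$. Divide $B_j$ by the square root of $\det B_j$ that is positive on $\mathbb R^d$. This changes neither $U_{ij}$ nor $Z$. Then use the same formula with logarithms $\Lambda_{ij}\in\mathfrak{so}(2)$ chosen to converge. $\square$

We turn to the arithmetic condition.

**Lemma 4.5.** *Let $\alpha$ be minimal. Suppose that there is an integer $\nu\ge1$ such that, for all large $R$, the vectors $k\in\mathbb Z^d$ with $|k|\le R$ and $\langle k\cdot\alpha\rangle\le R^{-\nu}$ lie on a line. Then $\alpha$ is admissible.*

**Proof.** Since $\zeta>0$ and $\zeta(R)\to0$, there are vectors $l$ of arbitrarily large norm $M$ such that $\langle l\cdot\alpha\rangle<\langle k\cdot\alpha\rangle$ for all $0<|k|<M$. Take such a pair $k,l$. If they are not collinear, then $\langle k\cdot\alpha\rangle>M^{-\nu}$ by hypothesis.

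If they are collinear, we may write $k=ak_0$ and $l=bk_0$, with $k_0\in\mathbb Z^d$ and integers $0<|a|<|b|\le M$. Let $\epsilon,\epsilon'$ be the differences between $k\cdot\alpha$, $l\cdot\alpha$ and the nearest integers. Then $b\epsilon-a\epsilon'$ is an integer, and it is non-zero because $|\epsilon'|<|\epsilon|$. Hence $|\epsilon|\ge1/(2M)$.

Thus $\zeta(R)\ge R^{-\nu-1}$ for $R=\lfloor M/2\rfloor$ and $M$ large. So (1.4) holds with $\tau=\nu+1$ and $\kappa=\nu(\tau+d+2)$. $\square$

**Proof of theorem 1.2.** Write $\det A=\mathbf e(k_0\cdot z)e^{n\phi(z)}$, with $k_0\in\mathbb Z^d$ and $\phi$ periodic and holomorphic. Subcriticality gives $\int\log|\det A(x+iy)|\,dx=0$ for all $|y|<h$. Hence $k_0=0$ and $\mathrm{Re}\,\hat\phi(0)=0$. The cocycle $e^{-\phi}A$ is then subcritical and has determinant one, so proposition 4.2 and lemma 4.4 apply to it. For the scalar factor, put
$$\psi_j=-\sum_{0<|k|\le j}\frac{\hat\phi(k)\,\mathbf e(k\cdot z)}{\mathbf e(k\cdot\alpha)-1}.$$
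The conjugates of $e^\phi$ by $e^{\psi_j}$ converge to $e^{\hat\phi(0)}$ uniformly on $\Omega_{h'}$. Multiplying the two sequences of conjugacies proves almost reducibility. In the case of $SL_2(\mathbb R)$ we take $\phi=0$.

For (i), (ii) and (iv), let $\alpha$ be minimal and not admissible. By lemma 4.5, for every $\nu$ there are arbitrarily large $R$ and non-collinear $k,l\in\mathbb Z^d$ with
$$|k|,|l|\le R,\qquad\langle k\cdot\alpha\rangle,\ \langle l\cdot\alpha\rangle\le R^{-\nu}.\tag{4.6}$$

Put $k'=l_1k-k_1l$, or $k'=k$ if $k_1=l_1=0$. Then $k'\ne0$, its first coordinate vanishes, $|k'|\le2R^2$ and $\langle k'\cdot\alpha\rangle\le2R^{1-\nu}$. So $(\alpha_2,\dots,\alpha_d)$ is not Diophantine. The same holds when any other coordinate is omitted, which proves (i).

For $d=2$, the integer $q=|k_1l_2-k_2l_1|$ satisfies $1\le q\le R^2$ and $\langle q\alpha_i\rangle\le2R^{1-\nu}$ for $i=1,2$. This proves (ii).

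For (iv), assume $\alpha\in[0,1]^d$, fix $\nu$, and let $2^{j-1}<R\le2^j$. The Gram determinant of $k,l$ is at least $1$. So (4.6) places $\alpha$ within $\epsilon_j=C2^{j(1-\nu)}$ of a subspace $\{x:k\cdot x=a,\ l\cdot x=b\}$ with $a,b\in\mathbb Z$. At most $C2^{j(2d+2)}$ such subspaces occur. The part of the cube within $\epsilon_j$ of one of them is covered by $C\epsilon_j^{2-d}$ balls of radius $\epsilon_j$. Since $\alpha$ is covered in this way for infinitely many $j$, the exceptional set has Hausdorff dimension at most $d-2+(2d+2)/(\nu-1)$. Now let $\nu\to\infty$.

For (iii), let $O_R$ be the open set of those $\alpha$ for which $\zeta(R)>R^{-d-1}$ and $\zeta(R^{2d+3})>R^{-(d+1)(2d+3)}$. Almost every $\alpha$ satisfies $\langle k\cdot\alpha\rangle\ge c|k|^{-d-1/2}$ for some $c>0$, and so belongs to $O_R$ for all large $R$. Hence $\bigcap_j\bigcup_{R\ge j}O_R$ is a dense $G_\delta$ set. Its elements satisfy (1.4) with $\tau=d+1$ and $\kappa=(d+1)(2d+3)$. $\square$
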